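\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,geometry}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{thmi}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]

\title{Asymptotically Conical Ricci-Flat K\"ahler Metrics on $\C^n$ Are Flat}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Twenty years ago Tian \cite{T} proved that a complete Ricci-flat K\"ahler metric on $\C^2$ with Euclidean volume growth is flat, and conjectured the same for $\C^n$. Counterexamples for all $n\ge3$ were found by Y.~Li \cite{Li}, Conlon and Rochon \cite{CR} and Sz\'ekelyhidi \cite{Sz}. In each of them the tangent cone at infinity has a singular link. What remains of the conjecture is the case of a smooth link, that is, of quadratic curvature decay. Such metrics are asymptotically conical by a theorem of Sun and Zhang \cite{SZ}.

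C.~Li and Zhou \cite{LZ} proved this case for $n=3$. Building on work of McLean \cite{McL}, they showed in every dimension that the asymptotic cone has the minimal log discrepancy of a smooth point. This reduces the problem to a conjecture of Shokurov. To our knowledge it has remained open for $n\ge4$. In this paper we solve it for all $n$, without Shokurov's conjecture.

Our method comes from Olsen's work on three-manifolds all of whose geodesics are closed \cite{O}. The critical manifolds of a periodic flow are the fixed point sets of cyclic groups. Olsen bounds their Betti numbers, concludes that all equivariant classes have the same parity, and obtains perfectness from the Lacunary Principle. The critical manifolds can then be counted against the known homology of the loop space. We carry this out for the Reeb flow on the link of a cone, with symplectic homology in place of the loop space.

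By a \emph{Fano cone} of \emph{index} $a$ we mean a normal affine variety $C=\Spec R$ of dimension $n\ge2$ with the following properties. The ring $R=\bigoplus_{k\ge0}R_k$ is graded with $R_0=\C$, and the resulting $\C^*$-action is effective. Away from the vertex $o$, the variety is smooth and carries a nowhere vanishing $n$-form $\Omega$, homogeneous of degree $a>0$. The link $Y$ of $C$ is a contact manifold whose Reeb flow is the action of $S^1\subset\C^*$. We call a Liouville domain $W$ \emph{ball-like} if it has the integral homology of a point and its symplectic homology vanishes over every field.

\begin{thmi}
Let $C$ be a Fano cone whose link bounds a ball-like domain. Then the action functional is perfect for positive $S^1$-equivariant symplectic homology with rational coefficients.
\end{thmi}

Perfectness turns out to determine the Hilbert series of the cone. For $\zeta\in S^1$ let $C^\zeta$ and $Y^\zeta$ be the fixed point sets of $\zeta$, and put $n_\zeta=\dim_\C C^\zeta$.

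\begin{thmi}
Let $C$ be a Fano cone of index $a$ whose link bounds a ball-like domain. Then every nonempty $Y^\zeta$ is a rational homology sphere, $\sum_\zeta n_\zeta=a$, and
\[
\sum_{k\ge0}(\dim R_k)\,t^k=\prod_{\zeta\in S^1}(1-\zeta t)^{-n_\zeta}.
\]
Moreover, $R_w\neq0$ for some $w$ with $0<w\le a/n$.
\end{thmi}

On a Ricci-flat cone a function of such low degree is the borderline case of the Lichnerowicz obstruction \cite{GMSY}. This gives our main result.

\begin{thmi}
Let $n\ge2$.
\begin{enumerate}
\item[(i)] A complete Ricci-flat K\"ahler metric on $\C^n$ with Euclidean volume growth and quadratic curvature decay is flat.
\item[(ii)] A Sasaki-Einstein manifold which is contactomorphic to the standard $S^{2n-1}$ is isometric to the unit sphere.
\end{enumerate}
\end{thmi}

Part (i) holds more generally for acyclic subcritical Stein manifolds; see Section~\ref{conseq}.

Several other ideas in the proof have been used before. Combining a large prime with a gap in the indices is due to Radeschi and Wilking \cite{RW}. Mazzucchelli and Radeschi \cite{MR} used it to prove perfectness for convex hypersurfaces with periodic Reeb flow, and rank bounds similar to Lemma~\ref{rank} appear in \cite{CGG}. Here no convexity is available, and we use the K\"ahler structure instead. Our use of the Hilbert series is modelled on the theorem of Kobayashi and Ochiai \cite{KO}.

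\section{Preliminaries}\label{prelim}

We fix notation for the closed Reeb orbits of a cone and state the facts about symplectic homology that we use. For a space $X$ we write $b(X;K)$ for the sum of its Betti numbers over a field $K$, and $b(X)=b(X;\Q)$.

Let $C$ be a Fano cone of index $a$. Thus $f(\tau x)=\tau^kf(x)$ for $f\in R_k$, and $\tau^*\Omega=\tau^a\Omega$. The link $Y$ is an $S^1$-invariant strictly pseudoconvex hypersurface which meets every orbit of $\R_{>0}$ in $C\setminus\{o\}$ once and transversally. Its complex tangencies are the kernel of a contact form $\alpha$ with Reeb flow $\phi_t(y)=e^{2\pi it}y$. The linearized flow on $\ker\alpha$ is unitary.

Let $m$ be the least common multiple of the orders of the isotropy groups on $Y$. For $T>0$ let $Y_T$ be the fixed point set of $\phi_T$. We call $T$ a \emph{period} if $Y_T\ne\emptyset$; all periods lie in $\frac1m\Z$. The components $F$ of $Y_T$ are the critical manifolds of action $T$. They are nondegenerate in the sense of Bott, because $\phi_T$ has finite order. The circle $\R/\Z$ that rotates loops acts on $F$ by $s\cdot y=\phi_{sT}(y)$, and $H^{S^1}_*(F)$ always refers to this action.

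We write $\dim F=2d-1$, where $d=d(F)$. The quotient $F/S^1$ is a projective variety of dimension $d-1$ with quotient singularities, and the Euler class $e$ of $F\to F/S^1$ is a nonzero multiple of an ample class. Hence $e^{d-1}\ne0$ and
\begin{equation}\label{lower}
b(F/S^1)\ge d(F).
\end{equation}
The rational cohomology of $F/S^1$ has a pure Hodge structure \cite{St}, so its Betti numbers of odd degree are even.

Now suppose that $Y$ bounds a ball-like domain $W$. After moving the boundary inside the completion, the Liouville form restricts to $\alpha$. Since $W$ is acyclic, $TW$ is a trivial complex vector bundle and $Y$ is an integral homology sphere. So $\det\ker\alpha$ has only one trivialization up to homotopy. It is given by the contraction of $\Omega$ with the Euler vector field, and in it the linearized flow has determinant $e^{2\pi iat}$.

Let $e^{2\pi i\theta_1},\dots,e^{2\pi i\theta_{n-1}}$, $0\le\theta_j<1$, be the eigenvalues of $d\phi_T$ on $\ker\alpha$ along $F$, and let $\theta=\sum\theta_j$. Exactly $d-1$ of the $\theta_j$ vanish. With fixed endpoints, the linearized flow is homotopic to a sum of rotations whose rotation numbers add up to $aT$. A rotation number $x$ contributes $2x$ to the Robbin-Salamon index if $x\in\Z$, and $2\lfloor x\rfloor+1$ otherwise. Therefore
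\[
\mu_{RS}(F,T)=2aT+n-d-2\theta .
\]
The homology of $F$ enters symplectic homology shifted by $\mu_{RS}-(d-1)$. \emph{Throughout the paper we lower the usual degrees by $n+1$.} The shift then becomes
\[
\lambda(F,T)=2(aT-\theta-d),
\]
which we call the index of $(F,T)$.

Let $K$ be a field, and let $0\le b<c\le\infty$, where $b$ and $c$ are not periods. We denote by $V_*^{(b,c)}$ the $S^1$-equivariant symplectic homology of $W$ over $K$ in the action window $(b,c)$, and by $N_*^{(b,c)}$ the nonequivariant one. For $b=0$ the constant orbits are left out. We use the following facts.

\begin{enumerate}
\item[(A)] For $b<c<c'$ there is a long exact sequence
\[
\cdots\to V_q^{(b,c)}\to V_q^{(b,c')}\to V_q^{(c,c')}\to V_{q-1}^{(b,c)}\to\cdots .
\]
The group $V^{(b,c)}$ is zero if $(b,c)$ contains no period, and $V^{(b,\infty)}=\varinjlim_cV^{(b,c)}$. The same holds for $N$. See \cite{V,BO1,BO2}.
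\item[(B)] If $T$ is the only period in $(b,c)$, then
\[
V_q^{(b,c)}\cong\bigoplus_F H^{S^1}_{q-\lambda(F,T)}(F;K),\qquad
N_q^{(b,c)}\cong\bigoplus_F H_{q-\lambda(F,T)}(F;K),
\]
where $F$ runs over the components of $Y_T$. These are the columns of the Morse-Bott spectral sequences of \cite[Theorem 5.4 and Appendix B]{KvK}. No local coefficients occur, since $TW$ is trivial and the linearized flow is unitary.
\item[(C)] There is a Gysin sequence \cite{BO1,BO2}
\[
\cdots\to N_{q+2}^{(0,c)}\to V_{q+2}^{(0,c)}\to V_q^{(0,c)}\to N_{q+1}^{(0,c)}\to\cdots .
\]
\end{enumerate}

We call the groups in (B) the \emph{contributions} of $T$. By (A), the dimension of $V_q^{(b,c)}$ is at most the total dimension of the contributions in degree $q$ of the periods in $(b,c)$, and likewise for $N$. The action functional is \emph{perfect} over $K$ if all connecting maps in the sequences (A) for $V$ vanish. In that case $V^{(0,\infty)}$ is the direct sum of all contributions.

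\section{Rational $S^1$-equivariant Perfectness of the Action Functional}\label{perfectness}

The model case is $C=\C^n$ with the standard grading, where $a=n$. The periods are the positive integers. The period $k$ has index $2n(k-1)$ and contributes the rational homology of $\C P^{n-1}$, so every even degree $q\ge0$ is filled exactly once. Any ball-like domain has the same total homology.

\begin{prop}\label{total}
If $W$ is ball-like, then over every field $K$
\[
V_q^{(0,\infty)}=\begin{cases}K,& q\ge0\text{ even},\\ 0,&\text{otherwise.}\end{cases}
\]
\end{prop}

\begin{proof}
The equivariant symplectic homology vanishes together with the nonequivariant one \cite{BO2}. The exact sequence that separates the constant orbits then identifies the positive part in the usual degree $j$ with $\bigoplus_{l\ge0}H_{j+n-1-2l}(W,\partial W;K)$. As $W$ is acyclic, this is $K$ for $j=n+1,n+3,\dots$ and zero otherwise.
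\end{proof}

In this section and the next, $C$ is a Fano cone of index $a$ whose link bounds a ball-like domain. We first collect what we need about indices. Part (c) is essentially the computation of the minimal discrepancy in \cite{LZ}.

\begin{lemma}\label{index}
Let $F$ be a component of $Y_T$ and $d=d(F)$.
\begin{enumerate}
\item[(a)] The index $\lambda(F,T)$ is even, and $\lambda(F,T+1)=\lambda(F,T)+2a$.
\item[(b)] We have $2aT-2n\le\lambda(F,T)\le2aT-2d$.
\item[(c)] If $k\ge0$ is an integer and $T>k$, then $\lambda(F,T)\ge2ak$. Furthermore, $a\ge n$.
\end{enumerate}
\end{lemma}

\begin{proof}
The determinant of $d\phi_T$ equals both $e^{2\pi iaT}$ and $e^{2\pi i\theta}$, so $aT-\theta\in\Z$. Since $\theta$ depends only on $T$ modulo $1$, this proves (a). Part (b) follows from $0\le\theta\le n-d$.

For (c) take $K=\Q$. By (b) there is a least index $\lambda_0$, and a largest period $T_0$ at which it occurs. Let $c=T_0+\frac1{2m}$. The period $T_0$ contributes in degree $\lambda_0$, and no period contributes in degree $\lambda_0-1$. Hence $V^{(0,c)}_{\lambda_0}\ne0$. By (a), the periods above $c$ have indices at least $\lambda_0+2$, so $V^{(c,\infty)}_{\lambda_0+1}=0$. Thus $V^{(0,c)}_{\lambda_0}$ injects into $V^{(0,\infty)}_{\lambda_0}$, and $\lambda_0\ge0$ by Proposition~\ref{total}. The first claim now follows from (a), and the second from $\lambda(Y,1)=2a-2n$.
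\end{proof}

We can now prove the first theorem of the introduction, in a more precise form.

\begin{thm}\label{perfect}
For every critical manifold $F$, the rational homology of $F/S^1$ vanishes in odd degrees. The action functional is perfect over $\Q$.
\end{thm}

\begin{proof}
We begin with an outline. The main step is the bound $b(Y_T)\le4$. Classical Smith theory, which gives the corresponding bound in \cite{O}, applies only when $\phi_T$ has prime power order. We look instead at the period $pT$ for a large prime $p$, with coefficients in $\F_p$. It has the same critical set as $T$, and it contributes in all large degrees. Near an integer period there are very few other classes, and this limits the size of that contribution. The bound leaves no room for odd homology, and the Lacunary Principle applies.

Fix a prime $p>2m$. We call a period $j/m$ \emph{divisible} if $p$ divides $j$.

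\begin{lemma}\label{modp}
Let $F$ be a component of $Y_T$ and $d=d(F)$.
\begin{enumerate}
\item[(a)] If $T$ is not divisible, then $H_q^{S^1}(F;\F_p)$ is zero for $q>2d-2$ and one dimensional for $q=2d-2$.
\item[(b)] If $T$ is divisible, then $\dim H_q^{S^1}(F;\F_p)=\frac12b(F;\F_p)$ for $q\ge2d-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $T=j/m$, and let $y\in F$ have least period $1/m_y$. The isotropy group of $y$ in $\R/\Z$ has order $Tm_y$. Since $j=(Tm_y)(m/m_y)$ and $p\nmid m$, this order is divisible by $p$ exactly when $j$ is.

In case (a) it follows that $H_*^{S^1}(F;\F_p)=H_*(F/S^1;\F_p)$, which vanishes above degree $2d-2$. The Gysin sequence of the Borel construction then identifies the group in degree $2d-2$ with $H_{2d-1}(F;\F_p)=\F_p$.

In case (b) the subgroup $\Z_p$ acts trivially on $F$. Hence $F\times B\Z_p$ is a circle bundle over the Borel construction of $F$. Its Euler class is $p$ times the universal one, so it vanishes modulo $p$. For the Poincar\'e series over $\F_p$ this gives $(1+x)P^{S^1}_F(x)=P_F(x)/(1-x)$. So for $q\ge2d-1$ the coefficient of $x^q$ in $P_F^{S^1}$ is the sum of the Betti numbers of $F$ whose degree has the parity of $q$. This is half of the total, because $\chi(F)=0$.
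\end{proof}

For integers $l\ge0$ put $c_l=\frac{pl}m+\frac1{2m}$.

\begin{lemma}\label{rank}
Over $\F_p$ we have $\dim V_q^{(0,c_l)}\le1$ for all $q\ge2apl/m$.
\end{lemma}

\begin{proof}
Put $q_0=2apl/m$. By Lemma~\ref{index}(b), a period $T$ contributes to $N$ only in degrees at most $2aT-1$. So $N_q^{(0,c_l)}=0$ for $q\ge q_0$. By (C), the dimension of $V_q^{(0,c_l)}$ for $q\ge q_0$ depends only on the parity of $q$. It therefore suffices to prove the bound in two consecutive degrees in this range.

Let $k$ be the integer with $pl/m+1\le k<pl/m+2$. As $p>2m$, no period in $(c_l,k]$ is divisible. We examine the contributions to $V^{(c_l,\infty)}$ in the degrees $2ak-2$ and $2ak-1$.
\begin{itemize}
\item A period $T\in(c_l,k)$ contributes only in degrees at most $2aT-2<2ak-2$, by Lemmas~\ref{index}(b) and \ref{modp}(a).
\item The period $k$ has the single critical manifold $Y$, of index $2ak-2n$. By Lemma~\ref{modp}(a) it contributes one class in degree $2ak-2$ and none above.
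\item A period $T>k$ contributes only in degrees at least $2ak$, by Lemma~\ref{index}(c).
\end{itemize}
Hence $V^{(c_l,\infty)}_{2ak-1}=0$ and $\dim V^{(c_l,\infty)}_{2ak-2}\le1$. Now consider the exact sequence
\[
V^{(c_l,\infty)}_{q+1}\to V_q^{(0,c_l)}\to V_q^{(0,\infty)}.
\]
For $q=2ak-2$ the left group is zero, and the right one is one dimensional by Proposition~\ref{total}. For $q=2ak-3$ the right group is zero, and the left one has dimension at most one. Finally $2ak-3\ge q_0+2a-3\ge q_0$, since $a\ge n\ge2$.
\end{proof}

\begin{prop}\label{four}
For every period $T$ we have $b(Y_T)\le4$.
\end{prop}

\begin{proof}
Write $T=l/m$ and work over $\F_p$. Since $p$ is prime to $m$, the maps $\phi_T$ and $\phi_{pT}$ generate the same group, so $Y_{pT}=Y_T$. Put $c=c_l-\frac1m$. The only period in $(c,c_l)$ is $pT$, which is divisible. By (B) and Lemma~\ref{modp}(b),
\[
\dim V_q^{(c,c_l)}=\tfrac12b(Y_T;\F_p)\qquad\text{for large }q.
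\]
The interval $(c_{l-1},c)$ contains finitely many periods, and none is divisible. Hence $V_q^{(0,c)}\cong V_q^{(0,c_{l-1})}$ for large $q$. By Lemma~\ref{rank}, both outer terms of
\[
V_q^{(0,c_l)}\to V_q^{(c,c_l)}\to V_{q-1}^{(0,c)}
\]
then have dimension at most one. Thus $b(Y_T)\le b(Y_T;\F_p)\le4$.
\end{proof}

We return to rational coefficients, for which $H_*^{S^1}(F)=H_*(F/S^1)$. Multiplication by $e$ on $H^*(F/S^1)$ has kernel and cokernel of equal dimension, so the Gysin sequence of $F\to F/S^1$ gives
\[
b(F)=2\dim\bigl(H^*(F/S^1)/e\,H^*(F/S^1)\bigr).
\]
Suppose that $H^j(F/S^1)\ne0$ for some odd $j$, and take the least such $j$. Then $H^0\oplus H^j$ injects into the quotient. As $\dim H^j$ is even, we get $b(F)\ge6$, contrary to Proposition~\ref{four}.

So $F/S^1$ has no odd homology. Since the indices are even, all contributions lie in even degrees, and every connecting map vanishes.
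\end{proof}

Perfectness allows us to count the classes that appear during one full turn of the flow.

\begin{cor}\label{count}
We have $\sum_{\zeta\in S^1}b(Y^\zeta/S^1)=a$.
\end{cor}

\begin{proof}
The sum is the total dimension of the rational contributions of the periods in $(0,1]$. By Lemma~\ref{index}, these lie in degrees at most $2a-2$, while the other periods contribute only in degrees at least $2a$. By Theorem~\ref{perfect} and Proposition~\ref{total}, the sum is the number of even integers in $[0,2a-2]$.
\end{proof}

\section{The Critical Manifolds and the Hilbert Series}\label{hilbert}

Corollary~\ref{count} bounds the dimensions of the fixed point sets from above. We will get the opposite bound from the poles of the Hilbert series $H(t)=\sum(\dim R_k)t^k$, and equality will determine both.

\begin{thm}\label{series}
Every nonempty $Y^\zeta$ is a rational homology sphere, $\sum_\zeta n_\zeta=a$, and $H(t)=\prod_\zeta(1-\zeta t)^{-n_\zeta}$.
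\end{thm}

\begin{proof}
The number $n_\zeta$ is the largest $d(F)$ among the components of $Y^\zeta$, and it is zero if $Y^\zeta$ is empty. So \eqref{lower} and Corollary~\ref{count} give
\begin{equation}\label{upper}
\sum_\zeta n_\zeta\le\sum_\zeta b(Y^\zeta/S^1)=a .
\end{equation}

Next we find the degree of the rational function $H$. Since $a>0$, the form $\Omega$ is square integrable near $o$, and therefore extends holomorphically to a resolution. It generates the canonical sheaf, so $C$ has a canonical singularity. By Elkik's theorem \cite{El} the singularity is rational, and hence Cohen-Macaulay. The graded canonical module is $R\Omega$, with Hilbert series $t^aH(t)$. By duality \cite[Section 4.4]{BH},
\[
t^aH(t)=(-1)^nH(1/t).
\]
As $H(0)=1$, this shows that $H$ has degree $-a$.

All poles of $H$ are roots of unity. Their orders are controlled by the following standard fact.

\begin{lemma}\label{poles}
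Let $M$ be a nonzero finitely generated graded $R$-module and $\zeta$ a root of unity. The Hilbert series $H_M$ has a pole of order at most $\dim(\Supp M\cap C^\zeta)$ at $\zeta$.
\end{lemma}

\begin{proof}
We use induction on $\dim\Supp M$. The module $M$ has a finite filtration whose quotients are shifts of modules $R/\mathfrak p$, with $\mathfrak p$ a homogeneous prime in the support. So we may assume that $M=R/\mathfrak p$.

If $V(\mathfrak p)\subseteq C^\zeta$, a homogeneous system of parameters shows that all poles have order at most $\dim V(\mathfrak p)$. Otherwise some $x\in V(\mathfrak p)$ is moved by $\zeta$. Then there is a homogeneous $f$ with $f(\zeta x)\ne f(x)$. Its degree $k$ satisfies $\zeta^k\ne1$, and $f\notin\mathfrak p$. We have $(1-t^k)H_M=H_{M/fM}$, and the induction hypothesis applies to $M/fM$.
\end{proof}

Let $D(t)=\prod_\zeta(1-\zeta t)^{n_\zeta}$. Since $n_\zeta=n_{\zeta^{-1}}$, the lemma shows that $DH$ is a polynomial. It has constant term $1$ and degree $\sum n_\zeta-a$. By \eqref{upper} this degree is zero. Hence $DH=1$ and $\sum n_\zeta=a$.

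Equality in \eqref{upper} forces $b(Y^\zeta/S^1)=n_\zeta$ for each $\zeta$. By \eqref{lower}, a nonempty $Y^\zeta$ is then connected, and the rational cohomology of $Y^\zeta/S^1$ is $\Q[e]/(e^{n_\zeta})$. By the Gysin sequence, $Y^\zeta$ is a rational homology sphere.
\end{proof}

The following corollary completes the second theorem of the introduction. Its proof is the classical estimate for an atom of a measure by the Fej\'er kernel.

\begin{cor}\label{low}
Let $w$ be the least positive integer with $R_w\ne0$. Then $nw\le a$.
\end{cor}

\begin{proof}
By Theorem~\ref{series},
\[
\log H(t)=\sum_{j\ge1}\frac{t^j}j\sum_\zeta n_\zeta\zeta^j .
\]
Since $H(t)=1+O(t^w)$, the sum $\sum_\zeta n_\zeta\zeta^j$ vanishes for $0<j<w$, and by conjugation for $-w<j<0$. It follows that
\[
\sum_\zeta n_\zeta\,\bigl|1+\zeta+\dots+\zeta^{w-1}\bigr|^2=w\sum_\zeta n_\zeta=wa .
\]
All terms on the left are nonnegative, and the term with $\zeta=1$ equals $nw^2$.
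\end{proof}

\section{Geometric Consequences}\label{conseq}

We now apply these results to Ricci-flat metrics. The Reeb flow of a Sasaki-Einstein manifold need not be periodic, so we first approximate it by periodic flows.

\begin{prop}\label{round}
Let $Y$ be a compact Sasaki-Einstein manifold of dimension $2n-1\ge3$ which bounds a ball-like domain. Then $Y$ is isometric to the unit sphere.
\end{prop}

\begin{proof}
The metric cone over $Y$ is Ricci-flat and K\"ahler. Let $r$ be its radius, $\xi=J(r\partial_r)$ the Reeb field and $\eta$ the contact form. Let $\T$ be the torus of holomorphic isometries generated by $\xi$. With its vertex added, the cone is a normal affine variety $\Spec R$; see \cite{vC}. The ring $R$ is the direct sum of its weight spaces $R_\beta$ for $\T$, and the functions in $R_\beta$ are homogeneous in $r$ of degree $\langle\beta,\xi\rangle$. This degree is positive except for the constants.

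The canonical bundle of the cone is flat, and $H_1(Y;\Z)=0$. So there is a nonzero parallel holomorphic $n$-form $\Omega$, unique up to a constant. It has a weight $A$ for $\T$, and $\langle A,\xi\rangle=n$ because $|\Omega|$ is constant.

Let $\xi'$ be a vector in the Lie algebra of $\T$ that generates a circle and is close to $\xi$. Then $\eta(\xi')>0$ and $\langle A,\xi'\rangle>0$. Since $R$ is finitely generated, we also have
\begin{equation}\label{compare}
\langle\beta,\xi'\rangle\ge\tfrac12\langle\beta,\xi\rangle\qquad\text{whenever }R_\beta\ne0 .
\end{equation}
Thus a positive multiple of $\xi'$ grades $R$ and makes $\Spec R$ a Fano cone. Its link is $Y$, with a constant multiple of $\eta/\eta(\xi')$ as contact form. The contact structure is unchanged, so Corollary~\ref{low} applies. It gives a weight $\beta\ne0$ with $R_\beta\neq0$ and
\[
n\langle\beta,\xi'\rangle\le\langle A,\xi'\rangle .
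\]
Now let $\xi'$ tend to $\xi$. By \eqref{compare} the numbers $\langle\beta,\xi\rangle$ stay bounded, so only finitely many weights $\beta$ occur. One of them therefore satisfies $0<\langle\beta,\xi\rangle\le1$.

We finish as in \cite{GMSY}. Put $\mu=\langle\beta,\xi\rangle$. A nonzero $f\in R_\beta$ is harmonic and homogeneous of degree $\mu$. Its restriction to $Y$ is an eigenfunction of the Laplacian with eigenvalue $\mu(\mu+2n-2)\in(0,2n-1]$. The Ricci curvature of $Y$ is $2n-2$. By the theorems of Lichnerowicz and Obata, the first positive eigenvalue is at least $2n-1$, with equality only for the unit sphere.
\end{proof}

The ball in $\C^n$ is ball-like, so this proves part (ii) of the third theorem of the introduction.

For part (i) we must find a ball-like domain. A complete Ricci-flat K\"ahler manifold $(M,g,J)$ is \emph{asymptotically conical} if the complement of a compact set can be identified with the region $\{r>1\}$ in a Ricci-flat K\"ahler cone $(g_0,J_0)$ with smooth compact link, in such a way that for some $\varepsilon>0$ and all $k\ge0$
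\[
|\nabla^k(g-g_0)|+|\nabla^k(J-J_0)|=O(r^{-\varepsilon-k}).
\]
Sun and Zhang \cite{SZ} proved that a complete Ricci-flat K\"ahler manifold with a parallel holomorphic volume form, Euclidean volume growth and quadratic curvature decay is asymptotically conical.

A Stein manifold of dimension $n$ is \emph{subcritical} if it has an exhausting strictly plurisubharmonic Morse function $\psi\ge0$ without critical points of index $n$. On $\C^n$ we can take $\psi=|z|^2$. Part (i) is therefore a special case of the next theorem.

\begin{thm}\label{flat}
Let $M$ be a subcritical Stein manifold of dimension $n\ge2$ with the integral homology of a point. Every complete Ricci-flat K\"ahler metric on $M$ with Euclidean volume growth and quadratic curvature decay is isometric to Euclidean space.
\end{thm}

\begin{proof}
Since $H_1(M;\Z)=0$, there is a parallel holomorphic volume form. So the metric is asymptotically conical. Let $Y$ be the link of the cone.

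By the decay of $J-J_0$, the function $r^2$ is strictly plurisubharmonic for $J$ on a neighborhood of some region $\{r\ge r_1\}$. Let $\chi$ be a smooth convex function which vanishes on $(-\infty,r_1^2]$ and has positive derivative elsewhere. Then $\chi(r^2)$ extends by zero to a plurisubharmonic function on $M$, which is strictly plurisubharmonic on $\{r>r_1\}$. Let $\sigma\ge0$ be a compactly supported function equal to $1$ near $M\setminus\{r>r_1\}$. For small $\delta>0$,
\[
\rho=\chi(r^2)+\delta\sigma\psi
\]
is nonnegative, exhausting and strictly plurisubharmonic on $M$.

For large $t$ the domain $W=M\setminus\{r>t\}$ is a regular sublevel set of $\rho$, and hence a Liouville domain. It is a deformation retract of $M$, so it is acyclic. As $t\to\infty$, the complex tangencies of $\partial W=\{r=t\}$ converge smoothly to the contact structure of $Y$. By Gray's theorem $\partial W$ is contactomorphic to $Y$ for large $t$.

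It remains to see that the symplectic homology of $W$ vanishes. Choose regular values $c<c'$ of $\psi$ with $W\subset\{\psi<c\}$, and let $B=\{\psi\le c'\}$. For a large constant $L$, let $\varphi$ be a regularized maximum of $\rho$ and $L(\psi-c)$. This function is strictly plurisubharmonic. It equals $\rho$ near $W$ and $L(\psi-c)$ near $\partial B$. So $W$ is a Liouville subdomain of $B$ for the structure defined by $\varphi$. Linear interpolation deforms this structure to the one defined by $L\psi$, which is subcritical. Hence $B$ has vanishing symplectic homology \cite{Ci}. Viterbo's transfer map to the symplectic homology of $W$ is a unital ring homomorphism \cite{V,Ri}, so the latter vanishes too.

Thus $W$ is ball-like, and $Y$ is the unit sphere by Proposition~\ref{round}. The asymptotic volume ratio of $M$ is then that of $\R^{2n}$. By the equality case of the Bishop-Gromov inequality, $M$ is isometric to $\R^{2n}$.
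\end{proof}

The Einstein condition is needed for the theorems of Lichnerowicz and Obata. Shokurov's conjecture predicts more, namely that every Fano cone whose link bounds a ball-like domain is isomorphic to $\C^n$; see \cite{LZ}. Theorem~\ref{series} determines the Hilbert series of such a cone from its fixed point sets, but we do not prove that it is smooth when it carries no Ricci-flat cone metric.

\end{document}
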